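\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\T}{\mathcal T}
\newcommand{\ii}{\mathbf i}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{A Vizing-type theorem for dense uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, to within one, the number of matchings needed to partition a dense uniform hypergraph. More precisely, fix $k\ge3$ and $\varepsilon>0$, and let $H$ be a $k$-uniform hypergraph of sufficiently large order $n$ with maximum degree $\Delta\ge\varepsilon n^{k-1}$. Then its chromatic index and fractional chromatic index satisfy $\chi'(H)\le\lceil\chi'_f(H)\rceil+1$. Moreover, $\chi'(H)\le\Delta+O(n^{k-2})$. No regularity, minimum degree or quasirandomness is assumed. The first bound is tight, and the error term in the second has the right order.
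\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-uniform hypergraph}, or \emph{$k$-graph}, $H$ consists of a finite vertex set $V(H)$ and a collection of distinct $k$-subsets of it, called edges. A \emph{matching} is a set of disjoint edges, and it is \emph{perfect} if its union is $V(H)$. We write $\deg_H(v)$ for the number of edges at a vertex $v$ and $\Delta(H)$ for the maximum degree.

The vertex degree conditions that force one perfect matching are now well understood. For $3$-graphs the minimum degree threshold was found in \cite{HPS,Khan,KOT}, and Zhang, Zhao and Lu \cite{ZZL} found the threshold for the degree sum of two adjacent vertices. For general $k$ the asymptotic minimum degree threshold follows from the recent proofs of Feige's conjecture, see \cite{MS}.

In this paper we study partitions of the whole edge set into matchings. The \emph{chromatic index} $\chi'(H)$ is the least number of matchings in such a partition. The \emph{fractional chromatic index} $\chi'_f(H)$ is the least total of nonnegative weights on the matchings of $H$ such that the matchings containing any given edge have total weight $1$. Clearly $\Delta(H)\le\chi'_f(H)\le\chi'(H)\le k\Delta(H)$. Vizing \cite{Viz} proved that $\chi'\le\Delta+1$ for graphs. For multigraphs, Kahn \cite{Kahn2} proved that $\chi'=(1+o(1))\chi'_f$, and the Goldberg--Seymour conjecture, proved by Chen, Jing and Zang \cite{CJZ}, gives $\chi'\le\chi'_f+1$.

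For $k\ge3$ the general results are asymptotic. Pippenger and Spencer \cite{PS} showed that $\chi'=(1+o(1))\Delta$ if every pair of vertices lies in $o(\Delta)$ edges. This applies to every $k$-graph of order $n$ that is \emph{dense}, by which we mean that $\Delta\ge\varepsilon n^{k-1}$ for a fixed $\varepsilon>0$. For dense $k$-graphs a theorem of Molloy and Reed \cite{MR} gives $\chi'\le\Delta+n^{k-1-1/k+o(1)}$, and refinements of the nibble method \cite{GK,KKMO} improve the exponent. Exact results have required strong hypotheses. Baranyai \cite{Bar} determined the chromatic index of complete $k$-graphs. Recently Cheng, Glock and Lane \cite{CGL} proved that $\chi'=\Delta$ for regular $k$-graphs with $k\mid n$ in which every $(k-1)$-set lies in at least $(1/2+o(1))n$ edges. Chaterjee, Ferber, Sales and Shurman \cite{CFSS} proved that $\chi'=\Delta$ for almost all $3$-graphs.

We determine the chromatic index of every large dense $k$-graph to within one. Let us first construct a dense $k$-graph $H^*$ with $\chi'(H^*)>\lceil\chi'_f(H^*)\rceil$. Let $m$ be even, $\lambda=\binom{3km}{k-2}$ and $D=\lambda(m-1)$. Take the Petersen graph with spokes $x_iy_i$, $1\le i\le5$, and call its ten other edges \emph{light}. Replace each spoke by a complete multigraph on $x_i$, $y_i$ and $m-2$ new vertices, in which $x_iy_i$ has multiplicity $\lambda-2$ and all other pairs, called \emph{ordinary}, have multiplicity $\lambda$. This gives a $D$-regular multigraph $P$. To obtain $H^*$, extend the copies of each ordinary pair by the $\lambda$ different $(k-2)$-subsets of one common set of $3km$ new vertices. Extend the copies of each remaining pair by different $(k-2)$-subsets of a private set of that size.

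Apart from the set of spokes, the Petersen graph has five perfect matchings. Each has four light edges, and together they cover each light edge twice and each spoke once. By parity, the light edges of a perfect matching of $P$ cover both or neither of $x_i,y_i$, so there are $0$ or $4$ of them. Since $4\nmid10$, we get $\chi'(H^*)\ge\chi'(P)>D$. On the other hand, give weight $1/2$ to each of the five sets of four light edges and weight $D-5/2$ to the empty set. Each of the five complete multigraphs splits into $D-2$ perfect matchings and two matchings that miss exactly $x_i$ and $y_i$. Complete the weighted sets to perfect matchings of $P$ by uniformly random choices among these, and extend the ordinary pairs by random disjoint $(k-2)$-sets. This shows that $\chi'_f(H^*)=D$.

Our main result says that the gap is never larger than it is in $H^*$.

\begin{theorem}\label{main}
For every $k\ge3$ and $\varepsilon>0$ there exists $n_0$ such that every $k$-graph $H$ of order $n\ge n_0$ with $\Delta(H)\ge\varepsilon n^{k-1}$ satisfies
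\[
\lceil\chi'_f(H)\rceil\le\chi'(H)\le\lceil\chi'_f(H)\rceil+1 .
\]
\end{theorem}

The same method gives the correct error term in the Pippenger--Spencer theorem for dense $k$-graphs.

\begin{theorem}\label{second}
For every $k\ge3$ and $\varepsilon>0$ there exists $C$ such that every $k$-graph $H$ of order $n$ with $\Delta(H)\ge\varepsilon n^{k-1}$ satisfies $\chi'(H)\le\Delta(H)+Cn^{k-2}$.
\end{theorem}

The order $n^{k-2}$ cannot be improved: when $k\nmid n$, the complete $k$-graph needs at least $\binom nk/\lfloor n/k\rfloor=\Delta+\Omega(n^{k-2})$ matchings. Taking the largest matching in the partition given by Theorem \ref{second}, we obtain the following.

\begin{corollary}
Every $k$-graph $H$ as in Theorem \ref{second} has a matching of size at least $|E(H)|/\Delta(H)-C/(k\varepsilon)$. In particular, if $H$ is regular, then it has a matching that misses at most $C/\varepsilon$ vertices.
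\end{corollary}

Section 2 outlines the proof and collects two tools. In Section 3 we prove our main lemma, and in Section 4 we deduce Theorems \ref{main} and \ref{second}. Some open problems appear in Section 5.

\medskip
\noindent{\bf Notation:}
From now on $k\ge3$ is fixed. A \emph{hypergraph} is a $k$-graph together with \emph{loops}, which are edges of size one. Loops may be repeated, and their copies count as different edges. We identify a hypergraph with its edge set. A \emph{perfect matching of a set} $U$ is a matching whose union is exactly $U$. The \emph{link} of $v$ is the family of $(k-1)$-sets $S$ for which $S\cup\{v\}$ is a $k$-edge. We write $[m]=\{1,\dots,m\}$, and $\one_S$ for the indicator vector of $S$. The notation $a\ll b$ means that $a>0$ is sufficiently small in terms of $b$ and $k$. We omit roundings that do not matter.

\section{Preliminaries and proof outline}

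Let $G$ be a hypergraph on $N$ vertices with a vertex partition $V_1,\dots,V_t$. The \emph{type} of a set $S$ is the vector $\ii(S)=(|S\cap V_1|,\dots,|S\cap V_t|)$. The type $\ii(F)$ of a family $F$ of edges is the sum of the types of its members. For a set $\T$ of types, $L(\T)$ is the lattice that it generates. Such lattices were introduced into matching problems by Keevash and Mycroft \cite{KM}.

Given $\beta>0$, call a loop \emph{heavy} if its multiplicity is at least $\beta N^{k-1}$. Let $\Gamma_\beta(G)$ be the graph on $V(G)$ in which two vertices are adjacent if their links share at least $\beta N^{k-1}$ sets or if both carry heavy loops. We say that $G$ is \emph{$(\beta,\T)$-rich} if
\begin{itemize}
\item[(R1)] every part has at least $\beta N$ vertices, every edge has its type in $\T$, and $\Delta(G)\le N^{k-1}/\beta$;
\item[(R2)] every $\tau\in\T$ is the type of at least $\beta N^k$ $k$-edges, or of heavy loops at $\beta N$ or more vertices;
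\item[(R3)] any two vertices in the same part are joined by at least $\beta N^3$ paths of length four in $\Gamma_\beta(G)$.
\end{itemize}
If $\xi\ll\beta$, then deleting at most $\xi N$ vertices, and at most $\xi N^{k-1}$ edges at each remaining vertex, leaves a $(\beta/2,\T)$-rich hypergraph. We use this without further comment.

Our proof has three steps.

\smallskip
\noindent{\bf Step 1.} We partition a rich, almost regular hypergraph into matchings with prescribed vertex sets.

\begin{lemma}\label{extend}
Let $1/N\ll\gamma\ll\beta$, and let $G$ be a $(\beta,\T)$-rich hypergraph on $N$ vertices. Let $U_1,\dots,U_D\subseteq V(G)$ satisfy $|U_c|\ge(1-\gamma)N$ and $\ii(U_c)\in L(\T)$. Suppose that every vertex $v$ lies in exactly $\deg_G(v)$ of these sets and that $\deg_G(v)\ge(1-\gamma)D$. Then $G$ can be partitioned into $M_1,\dots,M_D$, where $M_c$ is a perfect matching of $U_c$.
\end{lemma}

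\noindent{\bf Step 2.} To color $H$ with $D$ colors, we add loops to make it $D$-regular. We show that all but $o(n^k)$ of its edges then form a rich hypergraph. The other edges must be colored first, in such a way that Lemma \ref{extend} applies. We reduce this task to arranging a set of only $O(D)$ edges into $D$ matchings of bounded size, each satisfying a congruence (Lemma \ref{reduce}).

\smallskip
\noindent{\bf Step 3.} A fractional coloring solves this smaller problem fractionally. We round the solution by color-coding \cite{AYZ}, spoiling only $O(\log n)$ colors. The one additional color provides $n$ loops, which suffice to repair them.

\smallskip
We use the inequalities of Chernoff and McDiarmid, Hall's theorem, and the integrality of network flows. We also need Kahn's list version of the Pippenger--Spencer theorem.

\begin{lemma}\cite{Kahn1}\label{kahn}
Let $1/d,\xi\ll\delta$. Consider a family of nonempty sets of size at most $k$, with repetitions allowed, in which every vertex lies in at most $d$ members and every pair lies in at most $\xi d$ members. If each member has a list of at least $(1+\delta)d$ colors, then the members can be colored from their lists so that each color class is a matching.
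\end{lemma}

The next lemma will handle the exceptional vertices in Step 2.

\begin{lemma}\label{array}
Let $1/m\ll\delta\ll\eta$ and $D\ge m$. Consider an $m\times D$ array in which at most $\delta D$ cells of each row are blocked and the other cells are free. For each row $x$, column $c$ and symbol $\sigma$ from a set $\Sigma$, let $r_{x,\sigma}\ge\eta D$ and $a_{c,\sigma}$ be integers. Suppose that $\sum_\sigma r_{x,\sigma}$ is the number of free cells in row $x$, that $\sum_\sigma a_{c,\sigma}$ is the number of free cells in column $c$, and that
\[
\sum_c a_{c,\sigma}=\sum_x r_{x,\sigma},\qquad \Big|a_{c,\sigma}-\frac1D\sum_x r_{x,\sigma}\Big|\le\delta m .
\]
Then the free cells can be filled so that $\sigma$ appears $r_{x,\sigma}$ times in row $x$ and $a_{c,\sigma}$ times in column $c$.
\end{lemma}

\begin{proof}
Note that $|\Sigma|\le1/\eta$. In this proof implicit constants depend only on $\eta$. Fill the free cells independently, using $\sigma$ in row $x$ with probability proportional to $r_{x,\sigma}$. At most $O(\delta m)$ cells of a column are blocked. So the number of copies of $\sigma$ in column $c$ has mean $a_{c,\sigma}+O(\delta m)$ and variance at most $m$.

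Now correct each column separately. For each symbol that occurs too often, erase a uniformly random set of its copies of the size of the surplus. Then write the missing symbols in the erased cells. Since $a_{c,\sigma}\ge\eta m/2$, a given cell is erased with probability $O(\delta)$, even after conditioning on its content. The columns are independent, so by Chernoff's inequality there is an outcome with the following properties. Every $\sigma$ appears $r_{x,\sigma}+O(\delta D)$ times in row $x$. Any two rows show any prescribed ordered pair of symbols in at least $\eta^2D/2$ columns.

Fix $\sigma_0\in\Sigma$. If some $\sigma\ne\sigma_0$ appears too often in a row $x$, then it appears too rarely in a row $x'$. Find a column with $\sigma$ in row $x$ and $\sigma_0$ in row $x'$, exchange these two entries, and repeat. Each row takes part in $O(\delta D)$ exchanges, so a suitable column always exists. At the end all counts are correct.
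\end{proof}

\section{Proof of Lemma \ref{extend}}

In this section implicit constants depend only on $k$ and $\beta$. There are $O(1)$ possibilities for $\T$. Hence every vector $w$ in $L(\T)$, or in its real span, is an integer, respectively real, combination of $\T$ with coefficients $O(\|w\|)$.

We first find a single perfect matching. We use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, in the form developed in \cite{HPS,Han,LM}.

\begin{claim}\label{abs}
Let $G$ be $(\beta,\T)$-rich on $N$ vertices, with $N$ large, and let $f$ be a vertex set with $\ii(f)\in\T$. Then there are an integer $s\le4k^2$, a partition of $[s]$ and a partition of the disjoint union $f\cup[s]$ with the following properties. Each block contains at most one vertex of $f$, and $\Omega(N^s)$ injections $[s]\to V(G)\setminus f$ turn every block of both partitions into a $k$-edge or a heavy loop.
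\end{claim}

\begin{proof}
Choose a $k$-edge or heavy loop $f'$ of the same type as $f$, and pair each $u\in f$ with a vertex $u'\in f'$ in the same part. For each $u$ choose a path $u=a_0,a_1,\dots,a_4=u'$ in $\Gamma_\beta(G)$. For $j\in[4]$ let $S_j$ be a common member of the links of $a_{j-1}$ and $a_j$, or let $S_j=\emptyset$ if both carry heavy loops. All but an $O(1/N)$ proportion of the choices use distinct vertices outside $f$. The set $Z$ of chosen vertices is then partitioned by the sets $S_j\cup\{a_j\}$, while $Z\cup f$ is partitioned by $f'$ and the sets $S_j\cup\{a_{j-1}\}$. By (R2) and (R3), one of the $O(1)$ patterns of empty sets $S_j$ gives $\Omega(N^{|Z|})$ choices.
\end{proof}

\begin{lemma}\label{pm}
Let $1/N\ll\gamma\ll\beta$. Suppose that $G$ is $(\beta,\T)$-rich on $N$ vertices, that all its degrees are $(1\pm\gamma)d$ for some $d$, and that $\ii(V(G))\in L(\T)$. Then $G$ has a perfect matching.
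\end{lemma}

\begin{proof}
For every $s\le4k^2$, select each $s$-tuple of distinct vertices independently with probability $\gamma N^{1-s}$. With positive probability there are $O(\gamma N)$ selected tuples, $O(\gamma^2N)$ pairs of them intersect, and for every $f$ as in Claim \ref{abs} we select $\Omega(\gamma N)$ of the tuples given there. Discard the tuples that meet another one or have no perfect matching. We obtain a family $\mathcal Z$ of disjoint sets with perfect matchings such that, for every $f$, there are $\Omega(\gamma N)$ members $Z$ for which $Z\cup f$ has a perfect matching. Greedily choose a matching $M_0$, disjoint from the members of $\mathcal Z$, with $\gamma N$ edges of each type in $\T$. Delete the vertices of $\mathcal Z$ and $M_0$, and let $G'$ be the remaining hypergraph, with parts $V_i'$.

We next find a perfect fractional matching of $G'$. Give each edge weight $1/d=\Theta(N^{1-k})$. All weighted degrees are $1+O(\gamma)$. The weighted sum of the types of the edges differs from $\ii(V(G'))$ by a vector of size $O(\gamma N)$ in the span of $\T$. Each type has total weight $\Omega(N)$, so we can remove this difference by multiplying the weights of each type by a factor $1+O(\gamma)$. The weighted degree of $u$ is now $1+h(u)$, where $h(u)=O(\gamma)$ and $h$ sums to zero on each part.

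Weighted degree can be moved along an edge $ab$ of $\Gamma_{\beta/2}(G')$. To do so, shift weight evenly from the edges $S\cup\{a\}$ to the edges $S\cup\{b\}$, where $S$ runs over the common link, or from the loops at $a$ to the loops at $b$. For all distinct $u,v\in V'_i$, move $h(u)/|V_i'|$ from $u$ to $v$, divided evenly among the paths in (R3). Each edge of $\Gamma_{\beta/2}(G')$ carries $O(\gamma/N)$ in total, so the weight of each edge of $G'$ changes by $O(\gamma N^{1-k})$. All weights remain $\Theta(N^{1-k})$, and all weighted degrees become $1$.

Replace each edge of weight $w$ by $\lfloor N^kw\rfloor$ copies. The degrees are now $(1-o(1))N^k$, and every pair lies in $O(N^{k-1})$ edges. Lemma \ref{kahn} partitions the edges into $(1+o(1))N^k$ matchings. One of them covers all of $V(G')$ except a set $U$ of size $o(N)$. As $\ii(U)\in L(\T)$, we can add to $U$ the vertices of $o(N)$ edges of $M_0$ so that its type becomes a nonnegative integer combination of $\T$. Split the enlarged set into $o(N)$ sets $f$ with types in $\T$, and cover each of them together with its own member of $\mathcal Z$. The unused members of $\mathcal Z$ and $M_0$ complete the perfect matching.
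\end{proof}

The next lemma is the core of Step 1. It gives one small hypergraph $A$ that absorbs every subhypergraph of $R$ with a given degree sequence. In this respect $A$ resembles the omni-absorbers of Delcourt and Postle \cite{DP}. Our use of expanders is inspired by the templates of Montgomery \cite{Mon}.

\begin{lemma}\label{absorber}
Let $1/N\ll\mu\ll\beta$, let $G$ be $(\beta,\T)$-rich on $N$ vertices, and let $R_0\subseteq R\subseteq G$ with $\Delta(R)\le2\mu N^{k-1}/\beta$. Then there are $A\subseteq G\setminus R$ and a multiset of vertex sets of size $O(1)$, called \emph{holes}, such that
\begin{itemize}
\item[(i)] every vertex lies in $O(\sqrt\mu N^{k-1})$ holes;
\item[(ii)] if $R'\subseteq R$ has the same degree as $R_0$ at every vertex, then $A\cup R'$ can be partitioned into perfect matchings of the holes, one for each hole.
\end{itemize}
\end{lemma}

\begin{proof}
We first solve a formal version of the problem and then realize the solution in $G$.

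Consider the abelian group generated by symbols $[f]$, for vertex sets $f$ with $\ii(f)\in\T$, and $[u,v]$, for vertices $u,v$ in the same part, subject only to $[v,u]=-[u,v]$ and $[u,u]=0$. Define a homomorphism $\partial$ by $\partial[f]=\one_f$ and $\partial[u,v]=\one_u-\one_v$. The \emph{first} and \emph{second sides} of $[f]$ are $f$ and $\emptyset$, and those of $[u,v]$ are $\{u\}$ and $\{v\}$. A minus sign exchanges the sides. A \emph{gate} is an expression of one of the following forms:
\begin{itemize}
\item[(a)] $[f]-[f']-\sum_j[u_j,v_j]$, where $\ii(f)=\ii(f')\in\T$ and $u_j\mapsto v_j$ is a bijection from $f\setminus f'$ to $f'\setminus f$ that preserves the parts;
\item[(b)] $\sum_{f\in F}[f]-\sum_{f\in F'}[f]$, where $F,F'$ are partitions of the same set into sets with types in $\T$;
\item[(c)] $[u,v]+[v,w]+[w,u]$, for distinct $u,v,w$ in the same part.
\end{itemize}
The first sides of the terms of a gate $\rho$ partition a set $V(\rho)$, and the second sides partition the same set. In particular $\partial\rho=0$. The negative of a gate is again a gate.

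Put $B=\mu N^{k-2}$, so that $B\ge\sqrt N$. Choose vertex sets $Q_1,\dots,Q_N$, each containing a sufficiently large constant number of vertices from every part, so that every vertex lies in $O(1)$ of them. For $\tau\in\T$ fix $f_{\tau,j}\subseteq Q_j$ of type $\tau$. Assign an index $j(e)\in[N]$ to each $e\in R$ so that every vertex lies in $O(B)$ edges of each index; a random assignment does this. For $e\in R$ fix a gate of form (a) with $f=e$ and $f'=f_{\ii(e),j(e)}$, and write it as $[e]+\rho_e$.

\begin{claim}\label{gates}
There is a multiset $\mathcal G$ of gates with $O(1)$ terms each, such that every vertex lies in $V(\rho)$ for $O(BN)$ gates $\rho\in\mathcal G$ and the following holds. If $x\in\{0,\pm1\}^R$ and $\sum_ex_e\one_e=0$, then $\sum_ex_e\rho_e+\sum_{\rho\in\mathcal G'}\rho=0$ for some submultiset $\mathcal G'$ of $\mathcal G$.
\end{claim}

\begin{proof}
We reduce $\omega=\sum_ex_e\rho_e$ to zero by adding gates. The gates that may be used, and the bounds on their multiplicities, will not depend on $x$, and together they define $\mathcal G$. We have $\partial\omega=0$ throughout. Initially $\omega$ is the sum of $\sum_{\tau,j}y_{\tau,j}[f_{\tau,j}]$, with $y_{\tau,j}=O(BN)$, and a combination of symbols $[u,v]$ with coefficients $O(B)$.

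Let $K=\{b\in\mathbb Z^\T:\sum_\tau b_\tau\tau=0\}$ and fix a basis of $K$. Since $\partial\omega=0$, the vector $(\sum_jy_{\tau,j})_\tau$ lies in $K$. Its coordinates in the basis are $O(BN^2)$. For a basis vector $b$ and $j,j'\in[N]$, some subset of $Q_{j'}$ has two partitions whose numbers of sets of type $\tau$ differ by $b_\tau$ for every $\tau$. Take the corresponding gate (b), and use gates (a) to replace each of its sets by the set $f_{\tau,j}$ of the same type. The sum of these gates is $\sum_\tau b_\tau[f_{\tau,j}]$ plus $O(1)$ symbols $[u,v]$. We add or subtract such sums, spread evenly over the $N^2$ pairs $(j,j')$, until $\sum_jy_{\tau,j}=0$ for every $\tau$. We still have $y_{\tau,j}=O(BN)$.

For each $\tau$, sending $(y_{\tau,j}-y_{\tau,j'})/N$ from $j$ to $j'$, for all $j<j'$, cancels the numbers $y_{\tau,j}$. Hence an integer flow with values $O(B)$ does so too, and we realize it by gates (a). So far we have used, for each $(j,j')$, only $O(B)$ gates inside $Q_j\cup Q_{j'}$. Thus $\omega$ is now a combination of symbols $[u,v]$ with coefficients $O(B)$. In other words, it is an integer circulation on the complete graph of each part.

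Identify a part with $[m]$ and put $q=\lfloor\sqrt m\rfloor$. Call a pair $uv$ \emph{special} if $|u-v|\le q$ or $u\equiv v\pmod q$. Every vertex is in $O(\sqrt N)$ special pairs. For each other pair $u<v$ choose $w\in[m]$ with $|w-u|\le q$ and $w\equiv v\pmod q$. Use $O(B)$ gates (c) to replace $[u,v]$ by $[u,w]+[w,v]$. A vertex occurs in $O(N)$ of these triples, and a special pair in $O(\sqrt N)$ of them. So the circulation is now supported on special pairs and has values $O(B\sqrt N)$.

By repeated use of flow integrality, this circulation is a sum of $m$ integer circulations $\omega_z$, $z\in[m]$, whose values on any pair differ by at most one. These values are $O(B/\sqrt N+1)=O(B/\sqrt N)$. Because $\omega_z$ is a circulation,
\[
\omega_z=\sum_{u<v}\omega_z(u,v)\big([u,v]+[v,z]+[z,u]\big),
\]
and the terms with $z\in\{u,v\}$ vanish. Thus gates (c) cancel every $\omega_z$. A vertex occurs in $O(N^{3/2})$ of these triples, each used $O(B/\sqrt N)$ times, as required.
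\end{proof}

There is an absolute constant $d_0$ such that every finite set carries a multigraph of maximum degree at most $d_0$ in which each subset $Y$ sends at least $\min\{|Y|,|Y^c|\}$ edges to its complement $Y^c$, see \cite{HLW}. We call it an expander. A \emph{frame} for a symbol with sides $P,P'$ is a set $Z$ of size $O(1)$, disjoint from $P\cup P'$, together with $2d_0+1$ perfect matchings of $Z\cup P$ and $2d_0+1$ perfect matchings of $Z\cup P'$, all pairwise edge-disjoint.

To find frames for $[f]$, take $s$ and the injections from Claim \ref{abs}, and fix a prime $p>s+4d_0+2$. By convexity, as in \cite{Erd}, there are $\Omega(N^{sp})$ arrays $(z_{i,a})_{i\in[s],a\in\mathbb Z_p}$ of distinct vertices in which every choice of one entry for each $i$ is one of these injections. Let $Z$ be the set of entries. For each slope $j\in\mathbb Z_p$, the $p$ lines $\{z_{i,a+ij}:i\in[s]\}$ partition $Z$. Covering each line separately gives a perfect matching of $Z$. Covering one of the lines together with $f$ instead gives a perfect matching of $Z\cup f$. Every $k$-edge used has at least two vertices on its line, so different slopes use different $k$-edges. For heavy loops we use different copies. This gives a frame for $[f]$.

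For $[u,v]$, choose a set $S$ avoiding $u,v$ with $\ii(S\cup\{u\})\in\T$. The union of $S$ and disjoint frames for $[S\cup\{u\}]$ and $[S\cup\{v\}]$, both avoiding $u$ and $v$, is a frame for $[u,v]$.

A \emph{port} is an occurrence of a term in some $\rho_e$ or in some gate of $\mathcal G$. For each symbol, regarding $[v,u]$ as $-[u,v]$ when $u<v$, put an expander on the ports in which it occurs with either sign. Replace each edge of this expander by two parallel \emph{wires}. Each port $\pi$ will receive a frame $Z_\pi$ for its symbol. There are two kinds of holes.
\begin{itemize}
\item For each gate $\rho$, either from $\mathcal G$ or of the form $[e]+\rho_e$, take the union of $V(\rho)$ and the frames of its ports.
\item For each wire $\pi\pi'$ of a symbol with sides $P,P'$, take $P\cup P'\cup Z_\pi\cup Z_{\pi'}$.
\end{itemize}

We choose the $O(\mu N^k)$ frames greedily. A new frame avoids the $O(1)$ vertices already in the holes of its port, and the $O(\sqrt\mu N)$ vertices that already lie in $\sqrt\mu N^{k-1}$ frames. It also avoids $R$ and the edges of earlier frames, which together have maximum degree $O(\sqrt\mu N^{k-1})$. Since every block in Claim \ref{abs} has at most one vertex of $f$, these restrictions exclude only $O(\sqrt\mu N^{sp})$ arrays, and heavy loops always have unused copies. So the choice is possible, and (i) holds.

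The hole of a gate has two \emph{states}. In state $1$ each port covers its frame and the first side of its term. In state $0$ each port covers its frame and the second side. For the gate $[e]+\rho_e$, state $1$ also uses the edge $e$ itself. The hole of a wire also has two states: one of its ports covers its frame and $P$, and the other covers its frame and $P'$. In every state the hole is covered exactly.

As a reference configuration, put $[e]+\rho_e$ in state $1$ if and only if $e\in R_0$, put all gates of $\mathcal G$ in state $0$, and give each pair of parallel wires opposite states. Consider a port $\pi$ whose symbol has first side $P$ and second side $P'$. It lies in at most $2d_0+1$ holes. Suppose that it covers $P$ in $a_\pi$ of them and $P'$ in $a'_\pi$ of them. Put into $A$ exactly $a_\pi$ of its matchings of $Z_\pi\cup P$ and $a'_\pi$ of its matchings of $Z_\pi\cup P'$.

Given $R'$ as in (ii), apply Claim \ref{gates} to $x=\one_{R'}-\one_{R_0}$. Put $[e]+\rho_e$ in state $1$ if and only if $e\in R'$, and switch the gates of $\mathcal G'$ to state $1$. This changes each $a_\pi$ by $0$ or $\pm1$. By the claim, the changes sum to zero over the ports of each symbol. Hence their sum over a set $Y$ of these ports is at most $\min\{|Y|,|Y^c|\}$ in absolute value. By the max-flow min-cut theorem, they are cancelled by a flow in the expander with values $0,\pm1$. Switching one of two parallel wires sends one unit in whichever direction we wish. So we can restore every $a_\pi$, and then the holes use exactly the edges of $A\cup R'$.
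\end{proof}

\begin{proof}[Proof of Lemma \ref{extend}]
Note that $D=\Theta(N^{k-1})$. Choose constants with
\[
1/N\ll\gamma\ll\nu\ll\kappa\ll\mu\ll\beta .
\]
Put each edge of $G$ into $R$ independently with probability $\mu$, and each edge of $R$ into $R_0$ with probability $1-\kappa$. By Chernoff's inequality we may assume that $R$ is $(\mu^3,\T)$-rich, that its degrees are $(\mu\pm2\gamma)D$, and that the degrees of $R\setminus R_0$ are $(\kappa\mu\pm2\gamma)D$. Take $A$ and the holes from Lemma \ref{absorber}. By (ii), every hole has its type in $L(\T)$.

Fix a set $I$ of $\mu^{1/5}D$ colors. Greedily assign each hole to a color $c\in I$ so that the holes of color $c$ are disjoint subsets of $U_c$ covering at most $\mu^{1/5}N$ vertices. This is possible because at each step only $O(\sqrt\mu+\gamma+\mu^{3/10})D$ colors are excluded. For each $c\in I$ in turn, Lemma \ref{pm} gives a perfect matching of the rest of $U_c$ that avoids $R$, $A$ and the earlier matchings. Let $G_1$ be what remains of $G$ after we remove $R$, $A$ and these matchings, and let $J=[D]\setminus I$. By (ii) with $R'=R_0$, every vertex $v$ satisfies
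\begin{equation}\label{deg}
\deg_{G_1}(v)+\deg_{R\setminus R_0}(v)=|\{c\in J:v\in U_c\}| .
\end{equation}
It suffices to find edge-disjoint perfect matchings of the sets $U_c$, $c\in J$, in $G_1\cup R$ that together contain $G_1$. Indeed, by \eqref{deg} the unused part $R'$ of $R$ then has the same degrees as $R_0$, and (ii) completes the colors in $I$.

By \eqref{deg}, the degrees of $G_1$ are $D_1\pm3\gamma D$, where $D_1=|J|-\kappa\mu D$. Split $J$ into $J_1$ and $J_2$ with $|J_1|=D_1+\sqrt\gamma D$. Give each $e\in G_1$ the list $\{c\in J_1:e\subseteq U_c\}$, which omits at most $k\gamma D$ colors of $J_1$. Every pair lies in at most $N^{k-2}$ edges, so Lemma \ref{kahn} gives a proper coloring from these lists. Each vertex is missed by at most $2\sqrt\gamma D$ of its color classes. Hence at most $2\gamma^{1/4}D$ classes miss more than $\gamma^{1/4}N$ vertices. Uncolor these classes and move their colors to $J_2$. Now $|J_2|=(1\pm\frac12)\kappa\mu D$.

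We complete the colors $c\in J_1$ one at a time. Uncolor each edge of color $c$ independently with probability $\nu$, and let $W_c$ be the set of vertices of $U_c$ that color $c$ now misses. Then $\ii(W_c)\in L(\T)$. With high probability no vertex lies in more than $2\nu D$ of the sets $W_c$. As long as this holds for the earlier colors, the unused part $R^*$ of $R$ is $(\mu^3/2,\T)$-rich and has degrees $(\mu\pm3\nu)D$. Moreover, $R^*$ is determined before $W_c$ is chosen.

For fixed $j$, all but $O(\gamma^{1/4}N^j)$ $j$-tuples of vertices lie in $W_c$ with probability exactly $\nu^j$. The choice made for one edge affects $O(N^{j-1})$ tuples. Apply McDiarmid's inequality to the links, the common links, and the sets counted in (R1)--(R3). With probability $1-o(N^{-k})$ the following holds: if we multiply all loop multiplicities in $R^*[W_c]$ by $\nu^{k-1}$ and round down, then we get a $(\mu^3/4,\T)$-rich hypergraph with degrees $(1\pm\sqrt\nu)\nu^{k-1}\mu D$. By Lemma \ref{pm} it has a perfect matching, which we add to color $c$. With positive probability this succeeds for all $c\in J_1$.

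The uncolored edges of $G_1$ have maximum degree at most $3\nu D$. Distribute them greedily among the colors $c\in J_2$ so that color $c$ is a matching inside $U_c$ with at most $\sqrt\nu N$ edges. At each step only $O(\sqrt\nu D)$ colors are excluded. Finally, complete these colors one at a time with unused edges of $R$. Throughout, the used part of $R$ has maximum degree at most $2\kappa\mu D$, so Lemma \ref{pm} applies because $\kappa\ll\mu$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{second}}

Both theorems are proved by contradiction. We consider a sequence of $k$-graphs $H$ of order $n\to\infty$, together with integers $D$ such that $\varepsilon n^{k-1}\le\Delta(H)\le D=O(n^{k-1})$. Asymptotic notation now refers to this sequence, and we pass to subsequences freely. Let $V=V(H)$, and let $H^+$ be obtained from $H$ by adding $D-\deg_H(v)$ loops at each vertex $v$. Then $\chi'(H)\le D$ if and only if $H^+$ can be partitioned into $D$ perfect matchings.

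\begin{claim}\label{structure}
Along a subsequence there are fixed $t$, $\beta$, $\T$ and partitions $V=X\cup V_1\cup\dots\cup V_t$ with $|X|=o(n)$ such that the following holds. The edges of $H^+$ that avoid $X$ and have their types in $\T$ form a $(\beta,\T)$-rich hypergraph $G$ on $V\setminus X$, and every vertex outside $X$ lies in $o(D)$ edges of $H^+\setminus G$.
\end{claim}

\begin{proof}
Let $\Gamma=\Gamma_\theta(H^+)$, where $\theta\ll\varepsilon$, and let $r=\lceil4/\varepsilon\rceil$. Every vertex has at least $D/2$ loops or a link of size at least $D/2$. Vertices of the first kind are pairwise adjacent. By inclusion--exclusion, any $r$ vertices of the second kind include an adjacent pair. So $\Gamma$ has no independent set of size $r+1$.

We may assume that, for each rational $b>0$, the proportion of vertices of degree less than $bn$ in $\Gamma$ tends to a limit $\phi(b)$. Suppose that $\phi$ is always positive. Choose $b_1>\dots>b_{r+1}$ with $b_{j+1}<\phi(b_j)/(r+1)$. Then we can pick distinct nonadjacent vertices $v_{r+1},\dots,v_1$, in this order, with $v_j$ of degree less than $b_jn$. This is a contradiction. Hence for some $b>0$ all but $o(n)$ vertices have degree at least $bn$. Call these vertices \emph{normal}.

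We now use dependent random choice \cite{FS}. Put $\ell=\lceil b^{-1}\ln(8/b)\rceil$ and $\delta=b^2/(16\ell^3)$. Call an ordered pair \emph{bad} if it has fewer than $\delta n$ common neighbors in $\Gamma$. Let $N_1,\dots,N_\ell$ be the neighborhoods of independent random vertices. By Markov's inequality, with positive probability their union misses at most $bn/3$ normal vertices and they contain at most $2\ell\delta n^2$ bad pairs in total. Each normal vertex then has at least $bn/(2\ell)$ neighbors in some $N_i$, and we put it into a corresponding part $V_i$. For $u,v\in V_i$, at least $b^2n^2/(8\ell^2)$ pairs formed by a neighbor of $u$ and a neighbor of $v$ are not bad. So $\Omega(n^3)$ paths of length four join $u$ and $v$.

We may assume that every part has size $\Omega(n)$ or $o(n)$. Put the parts of size $o(n)$ and the vertices that are not normal into $X$. Similarly, every type of edge avoiding $X$ occurs $\Omega(n^k)$ or $o(n^k)$ times. Let $\T$ consist of the types of the first kind. Only $o(n^k)$ edges meet $X$ or have a type outside $\T$. Hence all but $o(n)$ vertices lie in $o(D)$ such edges, and we move the exceptions to $X$. A vertex outside $X$ lies in at most $|X|n^{k-2}=o(D)$ edges meeting $X$. The claim follows for a sufficiently small $\beta$.
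\end{proof}

We next classify the vertices of $X$. For $x\in X$ and $\sigma\in\mathbb Z^t$, let $r_{x,\sigma}$ be the number of edges $e$ with $e\cap X=\{x\}$ and $\ii(e\setminus\{x\})=\sigma$. Let $s$ be the number of possible vectors $\sigma$, including $\sigma=0$ for loops. Note that $\sum_\sigma r_{x,\sigma}=D-o(D)$. Fix constants
\[
\eta_{s+2}\ll\dots\ll\eta_2\ll\eta_1\ll1/t .
\]
For each $x\in X$ choose $h\in[s+1]$ such that no $r_{x,\sigma}/D$ lies in $[\eta_{h+1},\eta_h)$. Let $\Sigma$ be the nonempty set of those $\sigma$ with $r_{x,\sigma}\ge\eta_hD$. The edges counted by $r_{x,\sigma}$, $\sigma\in\Sigma$, are all but at most $2s\eta_{h+1}D$ of the edges at $x$. Partition $X$ according to the pair $(h,\Sigma)$. We may assume that the size of each class is bounded or tends to infinity. Let $X_0$ be the union of the bounded classes, and let $X_1,X_2,\dots$ be the other classes.

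An edge is \emph{principal} if it is counted by $r_{x,\sigma}$ for some $x\in X\setminus X_0$ and some $\sigma$ in the set $\Sigma$ of $x$. An edge is \emph{minor} if it is neither principal nor in $G$. Then
\begin{equation}\label{minor}
\text{every vertex outside $X_0$ lies in at most $\eta_1D$ minor edges.}
\end{equation}

From now on types refer to the partition $V_1,\dots,V_t,X_0,X_1,\dots$ of $V$. The type of an edge determines whether it is principal, minor or in $G$. Let $m_\tau$ be the number of edges of $H^+$ of type $\tau$. We may assume that every type is either \emph{scarce}, meaning that $m_\tau=O(D)$, or \emph{abundant}, meaning that $m_\tau/D\to\infty$. We apply these words to edges as well. Principal edges and edges of $G$ are abundant, and edges meeting $X_0$ are scarce.

Let $\Lambda$ be the lattice generated by the abundant types, and write $\equiv$ for congruence modulo $\Lambda$. Every vector of $\Lambda$ has $X_0$-coordinate zero. Principal types can be used to clear the coordinates $X_1,X_2,\dots$, and the sum of the types in $\T$ is positive on $V_1,\dots,V_t$. Therefore
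\begin{equation}\label{loops}
\begin{gathered}
\text{every integer vector with $X_0$-coordinate zero is congruent to}\\
\text{a nonnegative integer combination of the types of loops in $V_1,\dots,V_t$.}
\end{gathered}
\end{equation}

The number of parts, the number $T$ of edge types and the number of possibilities for $\Lambda$ are bounded in terms of $k$ and $t$ alone. By Dickson's lemma, a set of nonnegative integer vectors has finitely many minimal elements. So there is $C_0=C_0(k,t)$ such that every set $F$ of edges with $\ii(F)\equiv0$ splits into sets of at most $C_0$ edges with the same property. By the choice of $\eta_1$ we have $\eta_1\ll1/T,1/C_0$.

\begin{lemma}\label{reduce}
Suppose that the scarce edges can be partitioned into matchings $F_1,\dots,F_D$ with $|F_c|=O(1)$ and $\ii(F_c)\equiv\ii(V)$ for all $c$. Then $\chi'(H)\le D$ for large $n$.
\end{lemma}

\begin{proof}
We first decide how many edges of each abundant type each color will receive. In this proof $\tau$ ranges over abundant types. We want integers $a_{c,\tau}$ with
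\begin{equation}\label{counts}
a_{c,\tau}=\frac{m_\tau}D+O(1),\qquad\sum_ca_{c,\tau}=m_\tau,\qquad\ii(F_c)+\sum_\tau a_{c,\tau}\tau=\ii(V).
\end{equation}
As $H^+$ is $D$-regular, $\sum_c\ii(F_c)+\sum_\tau m_\tau\tau=D\,\ii(V)$. Hence $\ii(V)-\ii(F_c)-\sum_\tau\lfloor m_\tau/D\rfloor\tau$ is a bounded vector of $\Lambda$, so we can satisfy the first and third conditions. The error in the second is then a vector of size $O(D)$ in the lattice of integer relations among the abundant types. Write it in a fixed basis of this lattice and divide each coefficient evenly among the colors. This gives \eqref{counts}.

Next we color the abundant minor edges, one type at a time in increasing order of $m_\tau$. We use a switching argument of Sauer and Spencer \cite{SS}. Distribute the edges of type $\tau$, giving $a_{c,\tau}$ of them to color $c$, so as to minimize the number of intersecting pairs of the same color. Each color now has at most $2Tm_\tau/D$ edges. Suppose that an edge $e$ of type $\tau$ meets another edge of its color $c$. Edges of type $\tau$ avoid $X_0$. So by \eqref{minor}, at most $2k\eta_1m_\tau$ of them have a color in which some edge meets $e$, and at most $2kT\eta_1m_\tau$ of them meet an edge of color $c$. Some edge of type $\tau$ is of neither kind. Exchanging its color with that of $e$ contradicts minimality. Thus all colors remain matchings.

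Now consider a class $X_j$, $j\ge1$, with its pair $(h,\Sigma)$. Form an array with rows $X_j$ and columns $[D]$, and block the cell $(x,c)$ if color $c$ already covers $x$. At most $2s\eta_{h+1}D$ cells of each row are blocked. Identify each $\sigma\in\Sigma$ with the corresponding principal type. By \eqref{counts}, the numbers $r_{x,\sigma}$ and $a_{c,\sigma}$ satisfy the hypotheses of Lemma \ref{array} with $\eta=\eta_h$. Fill the array accordingly.

For each $x\in X\setminus X_0$ and each of its symbols $\sigma$ in turn, we match the $r_{x,\sigma}=\Omega(D)$ corresponding edges with the colors $c$ whose cell $(x,c)$ contains $\sigma$. Each of these edges meets $o(D)$ of these colors, by Claim \ref{structure}. Each color covers $o(n)$ vertices by \eqref{counts}, so it meets $o(n^{k-1})$ of these edges. By Hall's theorem we can assign the edges so that all colors remain matchings.

All edges outside $G$ are now colored, and every color covers $X$. Let $U_c$ be the set of vertices missed by color $c$. Then $|U_c|=n-o(n)$ and $\ii(U_c)=\sum_{\tau\in\T}a_{c,\tau}\tau$. Each $v\notin X$ lies in exactly $\deg_G(v)=D-o(D)$ of these sets. Lemma \ref{extend} completes the coloring.
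\end{proof}

Both proofs below use the following \emph{greedy insertion}. Suppose that some scarce edges form $D$ matchings of size $O(1)$. Let $F$ be a matching of at most $C_0$ further scarce edges that avoids $X_0$. By \eqref{minor}, $F$ meets at most $kC_0\eta_1D<D/2$ colors, and we add it to the smallest of the other colors. There are only $O(D)$ scarce edges, so the colors keep size $O(1)$ however often we do this.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is a sequence of counterexamples with $n\to\infty$, and put $D=\lceil\chi'_f(H)\rceil+1$. Set aside one \emph{spare} loop at every vertex. Take an optimal fractional coloring of $H$, and add weight to the empty matching to bring the total to $D-1$. Complete each matching with a uniformly random non-spare loop at each vertex that it misses. We obtain weights on the perfect matchings of $H^+$, of total $D-1$, under which every non-spare edge has weight $1$.

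The scarce edges of a perfect matching have total type congruent to $\ii(V)$. Their average number under our weights is $O(1)$. So $\ii(V)$ is congruent to a bounded vector $g$, which we may assume is fixed. By Dickson's lemma there is a constant $C_1\ge C_0$ such that the scarce edges of every perfect matching split into
\begin{itemize}
\item one \emph{main piece}, possibly empty, with at most $C_1$ edges and type congruent to $g$, and
\item \emph{null pieces}, each with at most $C_0$ edges and type congruent to $0$.
\end{itemize}
The $X_0$-coordinate shows that main pieces cover $X_0$ and that null pieces avoid it. The pieces inherit weights. The main pieces have total weight $D-1$, and every non-spare scarce edge has weight $1$.

We now round these weights. Order the edges of each piece as $e_1,e_2,\dots$. A random map $\varphi:V\to[C_1]$ sends every $e_i$ to $\{i\}$ with probability at least $C_1^{-kC_1}$. There are polynomially many pieces, so some family of $O(\log n)$ maps contains such a map for every piece. The \emph{pattern} of a piece records one such map, the sequence of the types of its edges, and whether it is main or null. There are $O(\log n)$ patterns. Let $w_P$ be the total weight of pattern $P$.

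An edge \emph{fits} position $i$ of $P$ if it has the $i$th type of $P$ and the map of $P$ sends it to $\{i\}$. The point of this definition is that any choice of one fitting edge for each position is a matching with the correct type. Our weights give a fractional assignment of edges to positions that they fit, in which each position of $P$ receives $w_P$. By flow integrality we can give each position of each pattern $P$ exactly $\lfloor w_P\rfloor$ fitting non-spare edges, using no edge twice. From these edges we assemble $\lfloor w_P\rfloor$ pieces of pattern $P$.

We obtain $D-r$ main pieces, where $1\le r=O(\log n)$, and give them distinct colors. Let $E_0$ consist of the non-spare scarce edges that lie in no piece, together with the spare loops at $X_0$. Then $|E_0|=O(\log n)$, and every vertex of $X_0$ lies in exactly $r$ edges of $E_0$.

Consider the edges $e\in E_0$ that meet $X_0$ one at a time. Choose a main piece, not chosen before, such that
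\begin{itemize}
\item none of its edges has two vertices in $X_0$;
\item it avoids $e\setminus X_0$;
\item its edges at $X_0$ are disjoint, outside $X_0$, from all edges displaced at earlier steps.
\end{itemize}
These conditions exclude at most $k\eta_1D+O(n^{k-2}\log n)$ pieces. Add $e$ to the chosen piece, and \emph{displace} from it the edges that meet $e$. In the end every vertex of $X_0$ lies in exactly $r$ displaced edges. Give one of them to each of the $r$ empty colors. Now all $D$ colors are matchings that cover $X_0$. Insert the null pieces and the remaining edges of $E_0$ greedily.

All but $O(\log n)$ colors have type congruent to $g$. For each other color, the difference between $g$ and its type is a bounded vector with $X_0$-coordinate zero. By \eqref{loops}, we can correct it by adding $O(1)$ spare loops at vertices of $V_1\cup\dots\cup V_t$ that the color misses. Loops of abundant types are congruent to zero, so we use only scarce ones. There are enough of these because $|V_i|=\Omega(n)$.

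Now every color has type congruent to $g$. Since $\ii(H^+)=D\,\ii(V)\equiv Dg$, the unused scarce spare loops have total type congruent to $0$. They are disjoint and avoid $X_0$, so we can split them into null pieces and insert these greedily. Lemma \ref{reduce} gives $\chi'(H)\le D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
If no $C$ works, then there is a sequence with $(\chi'(H)-\Delta(H))/n^{k-2}\to\infty$, and necessarily $n\to\infty$. Put $D=\chi'(H)-1$. There are at least $|V_i|(D-\Delta(H))$ loops in $V_i$, so they are abundant. By \eqref{loops}, $\Lambda$ consists of all integer vectors with $X_0$-coordinate zero. Hence every matching that covers $X_0$ satisfies the congruence in Lemma \ref{reduce}.

Give distinct colors to the $O(n^{k-2})$ edges with at least two vertices in $X_0$. Then, for each $x\in X_0$ in turn, match the remaining edges at $x$ with the colors that miss $x$. Both sets have the same size $D-o(D)$. Each of these edges meets $O(n^{k-2})$ of these colors and vice versa, so by Hall's theorem the colors can be kept matchings. Insert the other scarce edges greedily. Lemma \ref{reduce} gives $\chi'(H)\le D$, a contradiction.
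\end{proof}

\section{Concluding remarks}

We have shown that the chromatic index of a dense $k$-graph is determined to within one by its fractional relaxation. Density enters mainly through Claim \ref{structure}, which produces a bounded number of parts. Because we passed to subsequences, the proof gives no explicit value of $n_0$ or $C$. For sparse hypergraphs with large pair degrees, even the asymptotic equality of $\chi'$ and $\chi'_f$ is part of a conjecture of Kahn (see \cite{survey}), which our results do not address.

\begin{problem}
Is there $c=c(k)>0$ such that $\chi'(H)\le\lceil\chi'_f(H)\rceil+1$ for every $k$-graph $H$ of large order $n$ with $\Delta(H)\ge n^{k-1-c}$?
\end{problem}

For $k=2$, Vizing's theorem is the statement of Theorem \ref{second} with no density assumption. This suggests the following question.

\begin{problem}
Is there $C=C(k)$ such that every $k$-graph $H$ of order $n$ satisfies $\chi'(H)\le\Delta(H)+Cn^{k-2}$?
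\end{problem}

Finally, the $k$-graph $H^*$ has rather small density. In analogy with the overfull conjecture for graphs, one may ask when the additional color in Theorem \ref{main} becomes unnecessary.

\begin{problem}
For which $\alpha$ does every $k$-graph $H$ of large order $n$ with $\Delta(H)\ge\alpha\binom{n-1}{k-1}$ satisfy $\chi'(H)=\lceil\chi'_f(H)\rceil$?
\end{problem}

\end{document}
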